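\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newcommand{\g}{\mathfrak g}
\newcommand{\hh}{\mathfrak h}
\newcommand{\nn}{\mathfrak n}
\newcommand{\lat}{\mathfrak l}
\newcommand{\gh}{\hat{\mathfrak g}}
\newcommand{\gb}{\bar{\mathfrak g}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Hb}{\bar{\mathcal H}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\epsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
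\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Solutions to WDVV from Drinfeld--Sokolov hierarchies\\
of arbitrary grade, and the number of their branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bi-Hamiltonian generalized Drinfeld--Sokolov hierarchies attached to a regular conjugacy class without fixed vectors and to a regular element $\Lambda$ of arbitrary grade. Their dispersionless limit is shown to exist and to give algebraic solutions to WDVV, whose branches we count exactly. For a primitive class the number of branches equals the Euler characteristic of the affine Springer fibre of $\Lambda$. The proof also expresses the Euler characteristic of every elliptic homogeneous affine Springer fibre in the affine Grassmannian of a simple group through factorizations into reflections.
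\end{abstract}

\section{Introduction and discussion}

The WDVV equations for a function $F(t^1,\dots,t^r)$ and a constant non degenerate symmetric matrix $\eta$ are
\begin{equation}\label{eq:WDVV}
c_{abe}\,\eta^{ef}c_{fcd}=c_{cbe}\,\eta^{ef}c_{fad},\qquad
c_{abc}=\partial_a\partial_b\partial_cF,\qquad
\sum_a d_at^a\partial_aF=(3-d)F .
\end{equation}
The unity is called flat if $\eta_{ab}=c_{1ab}$ after a linear change of variables. In that case $F$ defines a Frobenius manifold \cite{Du}. Polynomial solutions come from the dispersionless limit of Drinfeld--Sokolov hierarchies \cite{DS,Kr}.

A generalized Drinfeld--Sokolov hierarchy of type I \cite{GHM,BGHM} depends on a regular conjugacy class $[w]$ in a Weyl group $W$ and on a regular element $\Lambda$, of some grade $i\geqslant1$, of the corresponding Heisenberg subalgebra. As a rule it has no naive dispersionless limit. O.~Pavlyk \cite{Pa} proposed to restrict first to the variety $\M_r$ of stationary points of the leading order flows. For a primitive class and $i=1$, under a non degeneracy assumption on $\M_r$, he obtained an algebraic solution of \eqref{eq:WDVV}. Y.~Dinar \cite{Di} carried out the construction for all distinguished nilpotent elements of semisimple type, again with $i=1$. These theorems do not give the degree of the algebraic function. It is known in explicit examples, see \cite{FVW}, and a relation with factorizations of $w$ into reflections was predicted in \cite{DLM}.

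Here we remove the restriction on the grade and determine the degree. We treat all untwisted bi-Hamiltonian hierarchies of type I with $\det(1-w)\ne0$. They include those of \cite{Pa,Di}, and nothing is assumed about $\M_r$. Let $N$ be the order of $w$, and let $\exp(2\pi\sqrt{-1}\,k_a/N)$, $0<k_a<N$, be its eigenvalues. Let $\Red(w)$ be the set of factorizations $w=s_{\alpha_1}\cdots s_{\alpha_r}$ into $r$ reflections. Our main result, Theorem~\ref{thm:main}, says that the limit exists and gives algebraic solutions of \eqref{eq:WDVV} with charge $1-2i/N$ and degrees $(i+k_a)/N$. The unity is flat exactly when $i<N$. For a primitive class there is a single algebraic function $F$, and
\begin{equation}\label{eq:intro}
\text{number of branches of }F\;=\;\frac{|\Red(w)|}{r!}\prod_{a=1}^r\frac{i+k_a}{N}\;=\;\chi(\Gr_\Lambda).
\end{equation}
Here $\Gr_\Lambda$ is the affine Springer fibre of $\Lambda$ in the sense of \cite{KL}. For other classes the middle term counts the different solutions, and the right one counts the sheets of $\M_r$.

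For the Coxeter class $\chi(\Gr_\Lambda)$ is known to be a rational Catalan number \cite{So}. In general it is a sum of Euler characteristics of Hessenberg varieties \cite{GKM,OY}. To our knowledge its evaluation in \eqref{eq:intro}, and in Theorem~\ref{thm:count} below, is new.

Several ideas are borrowed. Solutions to WDVV are built on spaces of coverings as in \cite{Du}, and degrees of maps are found from weights as in \cite{Lo}. Counting the most degenerate spectral curves by an Euler characteristic is the method of Yau and Zaslow, developed in \cite{Be,FGS}. The set on which we apply it is a variant of the moduli spaces of \cite{OY,BBMY}, and we describe its fibres by the product formula of \cite{Ngo}.

Section~\ref{sec:prel} fixes the notation and section~\ref{sec:hier} describes the hierarchies. In section~\ref{sec:curves} we attach solutions to WDVV to coverings of the line and count their branches. Section~\ref{sec:count} counts stationary points. The main theorem is proved in section~\ref{sec:limit} and illustrated in section~\ref{sec:ex}. The only argument that depends on the type of the Lie algebra is placed in the appendix.

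\section{Preliminaries}\label{sec:prel}

Let $\g$ be a simple Lie algebra of rank $r$ and $G$ its simply connected group. The invariant form $(\cdot|\cdot)$ is normalized so that long roots have square $2$. Put $\gh=\g[z,z^{-1}]$ and $\gb=\g((z^{-1}))$. We write $X_+$ for the polynomial part of $X$, and $\pr XY$ for the coefficient of $z^{-1}$ in $(X|Y)$.

Fix an integer $N>0$ and a semisimple $\rho\in\g$ such that $\ad\rho$ has integer eigenvalues. If $[\rho,X]=kX$, then $Xz^n$ has \emph{degree} $n+k/N$. The \emph{grade} is $N$ times the degree. Subscripts such as $m$ or $<m$ refer to the degree. The form $\pr\cdot\cdot$ pairs the degrees $m$ and $-1-m$.

Let $\Lambda\in\gh$ be homogeneous of degree $\nu=i/N>0$, with $\Lambda(1)$ regular semisimple. Let $\hh$ be the centralizer of $\Lambda(1)$, with Weyl group $W$ and coroot lattice $Q^\vee$. The automorphism $\sigma=\exp(2\pi\sqrt{-1}\ad\rho/N)$ acts on $\hh$ as a regular element $w\in W$. \emph{We assume throughout that $w$ has order $N$ and $\det(1-w)\neq0$.} Every regular class without fixed vectors occurs in this way, with any $i$ prime to $N$ \cite{Sp,OY}. The class is \emph{primitive} if it meets no proper reflection subgroup.

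Let $\Hs\subset\gh$ and $\Hb\subset\gb$ be the centralizers of $\Lambda$. Conjugation by $z^{\rho/N}$ turns $X\in\gh_m$ into $z^mX(1)$. In this way we also regard elements of $\Hb$ as $\hh$-valued series in $z^{-1/N}$ with monodromy $w$, and a prime denotes the $z$-derivative of such a series. No integer occurs as a degree in $\Hs$. Choose a homogeneous basis $b_1,\dots,b_r$ of $\bigoplus_{0<m<1}\Hs_m$, with degrees $m_a=k_a/N$. The collection of the $m_a$ is invariant under $m\mapsto1-m$.

\begin{lemma}[\cite{DS,GHM}]\label{lem:dress}
For $L\in\Lambda+\gb_{<\nu}$ there is $U\in\exp\gb_{<0}$ with $p=\Ad U(L)\in\Lambda+\Hb_{<\nu}$. The series $p$ is unique, and $U$ is unique up to a left factor in $\exp\Hb_{<0}$. Give weight $\nu-m$ to the component of $L$ of degree $m$. Then the component $p_m$ of $p$ is a polynomial of weight $\nu-m$, and its linear part is the projection of $L$ to $\Hs_m$. In the same way $\e\partial_x+L$ is conjugate to an operator $\e\partial_x+p$, whose components are differential polynomials.
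\end{lemma}

We put
\begin{equation}\label{eq:Na}
\N_a=-\pr{b_a'}{p},\qquad a=1,\dots,r .
\end{equation}
These are linear coordinates on the part of $p$ of degrees between $-1$ and $0$.

A \emph{lattice} is a subalgebra $\lat=\Ad g(\g[z])$ with $g\in G(\C[z,z^{-1}])$. It is its own orthogonal complement for $\pr\cdot\cdot$. Lattices are the points of the affine Grassmannian, and those containing $\Lambda$ form a projective variety $\Gr_\Lambda$ \cite{KL}. The gradation gives an action of $\C^\times$ on it, whose fixed locus $\Gr^0_\Lambda$ consists of the graded lattices. Hence $\chi(\Gr_\Lambda)=\chi(\Gr_\Lambda^0)$. All Euler characteristics are taken with compact supports.

\section{Type I hierarchies of arbitrary grade}\label{sec:hier}

For $\lat\in\Gr^0_\Lambda$ put
\[
\M_\lat=\bigl\{L\in\Lambda+\lat_{<\nu}\ :\ p\in\Lambda+\Hb_{<0}\bigr\}\big/\exp\lat_{<0}.
\]

\begin{lemma}\label{lem:affine}
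$\M_\lat$ is an affine space with coordinates of positive weights. The functions $\N_1,\dots,\N_r$ can be included among these coordinates.
\end{lemma}

\begin{proof}
The invariants of an element of $\lat_{<0}$ are polynomials in $z$ of negative degree. Such an element is therefore nilpotent, and $\Hs\cap\lat_{<0}=0$. So $\ad\Lambda$ is injective on $\lat_{<0}$. By the usual gauge fixing, each orbit meets $\Lambda+V$ exactly once, where $V$ is a graded complement of $[\Lambda,\lat_{<0}]$ in $\lat_{<\nu}$.

For $-1<m<\nu$ the projection $V_m\to\Hs_m$ is onto. Otherwise a nonzero element of $\Hs_{-1-m}$ would be orthogonal to $\lat$, and so would lie in $\lat_{<0}$. Thus the coordinates of the $p_m$, $-1<m<\nu$, are quasihomogeneous polynomials with independent linear parts. All weights are positive, so they are part of a global coordinate system on $V$.
\end{proof}

The bi-Hamiltonian structure of \cite{BGHM} is defined when the zeroth Kac coordinate of the gradation is positive, which means that
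\begin{equation}\label{eq:P}
\text{all eigenvalues of $\ad\rho$ are smaller than $N$.}
\end{equation}
This holds for the gradations of regular primitive classes \cite{Pa} and for those of \cite{Di}. We assume \eqref{eq:P} in the rest of this section. Then $\gh_{\geqslant0}\subset\g[z]$, elements of degree $\leqslant-1$ have no polynomial part, and $\nn=\g[z]_{<0}$ lies in $\g$.

The Lax operator is $\mathcal L=\e\partial_x+L$ with $L(x)\in\Lambda+\g[z]_{<\nu}$, taken modulo gauge transformations with values in $\exp\nn$. Let $\varphi,\psi$ be gauge invariant functionals, with gradients $X,Y\in z^{-1}\g[[z^{-1}]]$ relative to $\pr\cdot\cdot$. In this notation the Poisson pencil $\{\,,\}_\lambda=\{\,,\}_2-\lambda\{\,,\}_1$ of \cite{BGHM} reads
\begin{equation}\label{eq:pencil}
\{\varphi,\psi\}_\lambda=\frac1\e\int\pr X{P_\lambda Y}\,dx,\qquad
P_\lambda Y=[(zY)_+,\mathcal L]-(z-\lambda)[Y,L]_+ .
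\end{equation}
The integral is skew symmetric for arbitrary $X$ and $Y$.

\begin{lemma}[cf.\ \cite{BGHM}]\label{lem:central}
The densities $p_m(x)$ with $0<m<\nu$ are central for the pencil.
\end{lemma}

\begin{proof}
For $b(x)\in\Hs_{-1-m}$ the gradient of $\int\pr bp\,dx$ is $Y=\Ad U^{-1}(b)$. Indeed, $b$ commutes with $p$, and it is orthogonal to $\partial_x(\delta U\,U^{-1})$ by degree. Now $[Y,L]=\e Y_x-\e\Ad U^{-1}(b_x)$ has no polynomial part, and $(zY)_+\in\nn$. Hence $P_\lambda Y$ is a gauge transformation.
\end{proof}

We set these densities to zero; for $i=1$ there are none. The pencil then lives on the loop space of $\M=\M_{\g[z]}$. Its term of order $\e^{-1}$ is a pencil $A_\lambda=A_2-\lambda A_1$ of Poisson tensors on $\M$, given by $P_\lambda$ at $\e=0$.

\begin{definition}
The variety $\M_r\subset\M$ of \emph{stationary points} is the common zero set of the vector fields $A_2\,d\N_a$.
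\end{definition}

Let $Z_L$ denote the centralizer of $L$ in $\g[z]$.

\begin{lemma}\label{lem:ultra}
(i) At every point of $\M$ the kernel of $A_1$ is spanned by the $d\N_a$.

(ii) $L$ is stationary if and only if $\Ad U(Z_L)\subset\Hb$ projects onto $\Hs_{>0}$.
\end{lemma}

\begin{proof}
Put $R=\Ad U^{-1}(b_a')$. The gradient of $\N_a$ is $R_+-R$, and at $\e=0$
\[
P_\lambda(R_+-R)=\lambda[R_+,L]-m_a\bigl[(\Ad U^{-1}(b_a))_+,L\bigr].
\]
Since $R_+\in\nn$, we get $A_1d\N_a=0$. We also see that $A_2\,d\N_a=0$ if and only if $Z_L$ meets $(\Ad U^{-1}(b_a))_++\nn$. This says that $\Ad U(Z_L)$ meets $b_a+\Hb_{<0}$. As $Z_L$ is a $\C[z]$-module, (ii) follows.

It remains to bound the corank of $A_1$. By quasihomogeneity and semicontinuity it suffices to do so at $L=\Lambda$. A homogeneous covector on $V$ is an element $Y\in z^{-1}\g[z^{-1}]$, of degree in $(-1-\nu,0)$, orthogonal to $[\Lambda,\nn]$. If it lies in the kernel, then $[Y,\Lambda]_+=[n,\Lambda]$ for some $n\in\nn$ of the same degree. The element $[Y-n,\Lambda]$ has degree $>-1$ and is orthogonal to $\nn$, hence to all of $\g[z]$. It has no polynomial part, so it vanishes. Thus $Y-n\in\Hs$, and the covector is a combination of the $dp_m$ with $-1<m<\nu$. After restriction to $\M$ only the $d\N_a$ remain.
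\end{proof}

\begin{remark}
If $w$ had a fixed vector, the proof of Lemma~\ref{lem:central} would make the densities $p_0(x)$ central for the first bracket. The first metric of a limit that retains them would be degenerate. This is why we require $\det(1-w)\ne0$.
\end{remark}

\section{Curves attached to a conjugacy class}\label{sec:curves}

A \emph{marked curve} is given by a finite set $B\subset\C$ and a homomorphism $\pi_1(\C\setminus B)\to W$, with base point at $+\infty$. We require that the large circle go to $w$ and that the local monodromy $\gamma_y$ at each $y\in B$ be non trivial. Let $W'$ be the image and $\pi\colon\Sigma\to\mathbb P^1$ the corresponding Galois covering. A $W'$-equivariant meromorphic map $\Sigma\to\hh$ is a multivalued function of $z$, and its expansion at infinity lies in $\Hb$. Let $\A(\Sigma)$ be the space of such maps that have no poles over $\C$. Put
\[
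\kappa(\Sigma)=\frac12\Bigl(\sum_{y\in B}\rk(1-\gamma_y)-r\Bigr).
\]

\begin{lemma}\label{lem:RR}
The projection $\A(\Sigma)\to\Hs_{>0}$ is injective. Its cokernel, the space $(H^1(\Sigma,\mathcal O)\otimes\hh)^{W'}$, and the space of equivariant holomorphic $\hh$-valued $1$-forms all have dimension $\kappa(\Sigma)$. If $\kappa(\Sigma)=0$, every equivariant collection of principal parts belongs to a unique equivariant map.
\end{lemma}

\begin{proof}
The bundle $\mathcal E=(\pi_*\mathcal O\otimes\hh)^{W'}$ has rank $r$. It has no sections, since $\hh^w=0$. Its degree is minus the sum of the exponents in $[0,1)$ of all local monodromies, including $w$. The monodromies are real, so $\deg\mathcal E=-\frac12\sum_y\rk(1-\gamma_y)-\frac r2$. By Riemann--Roch, $\dim H^1(\mathcal E)=\kappa(\Sigma)$. The remaining claims follow from the exact sequence of principal parts and from Serre duality.
\end{proof}

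In particular $\kappa\geqslant0$. We call $\Sigma$ \emph{minimal} if $\kappa=0$. On a minimal curve each $b\in\Hs_{>0}$ extends to a unique $f_b\in\A(\Sigma)$.

Call $p\in\Lambda+\Hb_{<0}$ \emph{spectral} if $I(p)\in\C[z]$ for every invariant polynomial $I$. Such a $p$ is an algebraic function of $z$ whose generic values are regular. Its monodromy therefore defines a marked curve $\Sigma_p$, and $p\in\A(\Sigma_p)$. Minimal curves correspond bijectively to the spectral series with $\kappa(\Sigma_p)=0$, through $p=f_\Lambda$.

A minimal curve has at most $r$ finite branch points. If it has exactly $r$, say $u_1,\dots,u_r$, then the local monodromies are reflections $s_{\alpha_j}$. These curves form a manifold $\Hur$, which covers the space of unordered configurations $\{u_j\}$ with degree $|\Red(w)|$. It is not empty, because every element of $W$ without fixed vectors is a product of $r$ reflections. By Lemma~\ref{lem:RR} the $f_b$ depend holomorphically on the branch points.

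Put $\zeta_j=\sqrt{2(z-u_j)}$, and let $e_j$ be a multiple of $\alpha_j$ with $(e_j|e_j)=2$. Near $u_j$ the odd part in $\zeta_j$ of an equivariant map is parallel to $e_j$, and the even part is orthogonal to $e_j$. Let $\phi_j$ be the map whose only principal part, up to equivariance, is $e_j/\zeta_j$. Let $\psi_j(b)e_j$ be the coefficient of $\zeta_j$ in $f_b$. We abbreviate
\[
f_a=f_{b_a},\qquad p=f_\Lambda,\qquad\psi_{ja}=\psi_j(b_a),\qquad\psi_j=\psi_j(\Lambda),\qquad E=\sum_ju_j\partial_{u_j}.
\]

\begin{lemma}
For homogeneous $b\in\Hs_{>0}$ one has
\begin{gather}
\partial_{u_j}f_b=-\psi_j(b)\phi_j,\qquad f_a'=\sum_j\psi_{ja}\phi_j,\qquad zf_b'+Ef_b=(\deg b)f_b,\label{eq:rauch}\\
(\phi_j|\phi_k)=\frac{\delta_{jk}}{z-u_j},\qquad\pr{b'}{\phi_j}=\psi_j(b).\label{eq:orth}
\end{gather}
\end{lemma}

\begin{proof}
In the first two identities both sides have the same principal parts. The third expresses the simultaneous rescaling of $z$ and the $u_j$. The function $(\phi_j|\phi_k)$ is rational, vanishes at infinity and has the stated pole. Finally $\pr{b'}{\phi_j}=\pr{f_b'}{\phi_j}$ by degree. The rational function $(f_b'|\phi_j)$ is regular at all finite points except $u_j$, where its residue is $\psi_j(b)$.
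\end{proof}

\begin{lemma}\label{lem:generic}
Outside a subset of measure zero in $\Hur$ the following holds. All $\psi_j$ are nonzero. The value $p(u_j)$ lies only on the mirror of $\alpha_j$. At every other $z\in\C$ a branch of $p$ meets at most one mirror, and meets it transversally.
\end{lemma}

\begin{proof}
If $\psi_j$ vanished on an open set, then $p$ would not depend on $u_j$, by \eqref{eq:rauch}. This is impossible, since $u_j$ is a branch point of $p$.

Suppose now that all $\psi_j\ne0$. By \eqref{eq:rauch} and \eqref{eq:orth}, the map $u\mapsto p(z)$ is a local isomorphism to $\hh$ whenever $z$ is not a branch point. By Sard's theorem, for almost all $u$ the map $z\mapsto p(z)$ is transversal there to all mirrors and to their intersections. The derivatives of $p(u_j)$ with respect to $u_k$, $k\ne j$, are the $r-1$ independent vectors $-\psi_k\phi_k(u_j)$. So $p(u_j)$ is a generic point of its mirror.
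\end{proof}

The functions $\N_a$ are defined on $\Hur$ by \eqref{eq:Na}. Put
\[
\eta_{ab}=\pr{b_a'}{b_b'},\qquad t^a=\eta^{ab}\N_b,\qquad\Omega_{ab}=-\pr{b_a'}{f_b}.
\]
The matrix $\eta$ is constant and non degenerate. The functions $\N_a$, $t^a$ and $\Omega_{ab}$ are homogeneous for $E$, of degrees $\nu+m_a$, $d_a=1+\nu-m_a$ and $m_a+m_b$ respectively.

\begin{proposition}\label{prop:wdvv}
Where all $\psi_j\neq0$, the $t^a$ are local coordinates on $\Hur$, and
\begin{equation}\label{eq:F}
F=\frac1{2+2\nu}\sum_{a,b}\frac{d_ad_b}{1+\nu+m_a}\,t^at^b\,\Omega_{ab}
\end{equation}
is a semisimple solution of \eqref{eq:WDVV} with $d=1-2\nu$. Its canonical coordinates are the $u_j$. Its pencil of contravariant metrics is
\begin{equation}\label{eq:metric}
g_\lambda=\sum_j\frac{u_j-\lambda}{\psi_j^2}\,\partial_{u_j}\otimes\partial_{u_j}.
\end{equation}
The unity is flat if and only if $\nu<1$. The Hessian of $F$ is $\Omega$, and $\Omega$ separates the points of $\Hur$.
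\end{proposition}

\begin{proof}
From \eqref{eq:rauch} and \eqref{eq:orth} we get
\[
\eta_{ab}=\pr{f_a'}{f_b'}=\sum_j\psi_{ja}\psi_{jb},\qquad
\partial_{u_j}\N_a=\psi_j\psi_{ja},\qquad
\partial_{u_j}\Omega_{ab}=\psi_{ja}\psi_{jb}.
\]
So $(\psi_{ja})$ is invertible, $\partial/\partial t^a=\sum_j(\psi_{ja}/\psi_j)\partial_{u_j}$, and $\eta_{ab}\,dt^adt^b=\sum_j\psi_j^2du_j^2$. The derivatives
\[
\frac{\partial\Omega_{ab}}{\partial t^c}=\sum_j\frac{\psi_{ja}\psi_{jb}\psi_{jc}}{\psi_j}
\]
are symmetric in $a,b,c$. They are the structure constants of the associative product whose idempotents are the $\partial_{u_j}$. By homogeneity $\Omega$ is symmetric, and Euler's identity, used twice, shows that it is the Hessian of \eqref{eq:F}. This gives \eqref{eq:WDVV} and \eqref{eq:metric}.

The unity $\sum_j\partial_{u_j}$ sends $\N_a$ to $\sum_j\psi_j\psi_{ja}$. If $\nu<1$, then $\Lambda$ is a combination of the $b_a$ and these sums are constant. If $\nu>1$, they have positive degrees and do not all vanish.

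Lastly, \eqref{eq:rauch} gives
\[
zf_a'-m_af_a=\sum_ju_j\psi_{ja}\phi_j=\sum_{b,c}(m_a+m_b)\,\Omega_{ab}\,\eta^{bc}f_c'.
\]
This determines the terms of $f_a$ of negative degree recursively from $\Omega$. The $f_a'(z)$ form a basis of $\hh$ for generic $z$, so they determine the monodromy and hence the curve.
\end{proof}

\begin{proposition}\label{prop:degree}
Let $S$ be a connected component of $\Hur$, of degree $n_S$ over the configuration space. Then $\N=(\N_1,\dots,\N_r)\colon S\to\C^r$ has generic degree
\[
\frac{n_S}{r!}\prod_{a=1}^r(\nu+m_a),
\]
and $F$ is integral over $\C[t]$.
\end{proposition}

\begin{proof}
The elementary symmetric functions of the $u_j$ map $S$ to $\C^r$. Let $\bar S$ be the normalization of this $\C^r$ in $S$. It is an affine variety, and $E$ grades its ring of functions by non negative elements of $\frac1N\Z$.

Write $f_b=\sum_mf_{b,m}z^m$ and fix a $W$-invariant Hermitian norm on $\hh$. For $\varrho>\max|u_j|$, Stokes' formula gives
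\begin{equation}\label{eq:area}
0\leqslant\frac1\pi\int_{|z|<\varrho}|f_b'|^2=\sum_mm\,|f_{b,m}|^2\varrho^{2m}.
\end{equation}
The terms with $m>0$ are those of $b$. Hence all coefficients of $f_b$ stay bounded when the $u_j$ do. Therefore $\N_a$, $\Omega_{ab}$ and $F$ are regular on $\bar S$.

We claim that the common zeros of the $\N_a$ in $\bar S$ lie over $u=0$. Take a sequence in $S$ along which the $u_j$ converge and $\N\to0$. By \eqref{eq:area} we may assume that $p$ converges for large $|z|$. The polynomials $I(p)$ then converge too, and the limit $p^*$ of $p$ is spectral.

Let $n_y$ be the number of the $u_j$ that tend to $y\in\C$. On a small circle around $y$ the values of $p^*$ are regular, so its monodromy there is eventually that of $p$. Thus $\gamma_y$ is a product of $n_y$ reflections, and $\rk(1-\gamma_y)\leqslant n_y$. Since $\sum_yn_y=r$ and $\kappa\geqslant0$, equality holds for every $y$. So $\Sigma_{p^*}$ is minimal, and each limit of a $u_j$ is one of its branch points.

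As $\N(p^*)=0$, the series $p^*-\Lambda$ has degree less than $-1$. Then the equivariant form $z\,dp^*-\nu p^*dz$ is holomorphic on all of $\Sigma_{p^*}$. By Lemma~\ref{lem:RR} it is zero. Hence $p^*=\Lambda$, whose only finite branch point is $0$. This proves the claim.

It follows that $\C[\bar S]$ is a finite graded module over $\C[\N]$. It is also a finite module, of rank $n_S$, over a polynomial ring with generators of degrees $1,\dots,r$. In both descriptions the leading coefficient of its Hilbert series is the rank divided by the product of the degrees. Comparing the two gives the formula.
\end{proof}

\section{Finite dimensional geometry of stationary points}\label{sec:count}

Condition \eqref{eq:P} is not needed in this section. Put $K_\infty=\C((z^{-1}))$. Let $\X$ be the set of pairs $(L,U)\in\g[z]\times G(K_\infty)$ such that $p=\Ad U(L)\in\Lambda+\Hb_{<0}$, modulo
\[
(L,U)\sim(\Ad g^{-1}(L),\ \tau Ug),\qquad g\in G(\C[z]),\quad\tau\in\exp\Hb_{<0}.
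\]
The series $p$ is spectral. Let $\X_p$ be the set of points with a given $p$, and $\X(c)$ the set of points with $\N=c$.

As in Lemma~\ref{lem:ultra}, call a point of $\X$ \emph{stationary} if $\Ad U(Z_L)$ projects onto $\Hs_{>0}$. For $X\in Z_L$ the series $\Ad U(X)$ is an algebraic function with the same monodromy as $p$, and its invariants are polynomials. Thus $\Ad U(Z_L)\subset\A(\Sigma_p)$. By Lemma~\ref{lem:RR},
\begin{equation}\label{eq:stat}
(L,U)\text{ is stationary}\iff\Sigma_p\text{ is minimal and }\Ad U(Z_L)=\A(\Sigma_p).
\end{equation}

\begin{proposition}\label{prop:cells}
$\X$ is the disjoint union of the spaces $\M_\lat$, $\lat\in\Gr^0_\Lambda$. For the resulting structure of a constructible set, $\chi(\X(c))=\chi(\Gr_\Lambda)$ for every $c\in\C^r$.
\end{proposition}

\begin{proof}
By the Birkhoff decomposition, $U=U_1g_1$ modulo $G(\C[z])$, where $U_1\in\exp\gb_{<0}$ and $\lat=\Ad g_1(\g[z])$ is a graded lattice. This lattice is spanned by the leading terms of $\Ad U(\g[z])$, so it is unique. The factor $U_1$ is unique modulo $\exp\lat_{<0}$. The element $\Ad g_1(L)=\Ad U_1^{-1}(p)$ lies in $\lat$ and has leading term $\Lambda$. So $\Lambda\in\lat$, and we obtain a point of $\M_\lat$. Lemma~\ref{lem:dress} provides the inverse map.

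Cut $\Gr_\Lambda^0$ into finitely many pieces over which $g_1$ and the slice $V$ can be chosen algebraically. This makes $\X$ a finite union of varieties. By Lemma~\ref{lem:affine}, all fibres of $\X(c)\to\Gr_\Lambda^0$ are affine spaces.
\end{proof}

We now compute $\chi(\X(c))$ a second time, from the fibres $\X_p$.

\begin{lemma}\label{lem:modl}
Let $Y$ be a complex constructible set and $\ell$ a prime. Let $\theta\colon Y\to Y$ satisfy $\theta^\ell=1$, and suppose that its graph is a countable union of constructible sets. Then $\chi(Y)\equiv\chi(Y^\theta)\pmod\ell$.
\end{lemma}

\begin{proof}
By Baire's theorem and Noetherian induction, a countable cover of $Y$ by constructible sets has a finite subcover. So the graph is constructible. Then $Y\setminus Y^\theta$ can be cut into finitely many $\theta$-stable varieties on which $\theta$ is an automorphism. It generates a free action of $\Z/\ell$ on each.
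\end{proof}

Fix a spectral $p$, and let $\Sigma=\Sigma_p$ have group $W'$. Put $K=\C(z)$, with completions $K_y\supset\mathcal O_y$ and adele ring $\mathbb A$. The fields $K$ and $K_y$ are $C_1$. So the multiplicative groups of their finite Galois extensions are cohomologically trivial, and remain so after tensoring with a Galois module that is free of finite rank over $\Z$ \cite[Ch.~IX, X]{Se}. In particular tori over these fields have trivial $H^1$, and regular semisimple elements with equal invariants are conjugate.

The Kostant section now provides a point $(L,U)\in\X_p$. Let $T$ be the centralizer of $L$ over $K$. This torus splits over $\C(\Sigma)$, with cocharacter lattice $Q^\vee$. By cohomological triviality, the norm identifies $T(K)$ with the $W'$-coinvariants of $\C(\Sigma)^\times\otimes Q^\vee$, and similarly for each $K_y$. Let $T_y^0\subset T(K_y)$ be the group of norms of units. Then
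\begin{equation}\label{eq:pic}
T(K)\backslash T(\mathbb A)/\textstyle\prod_yT^0_y=(\Pic\Sigma\otimes Q^\vee)_{W'} .
\end{equation}
At infinity the constants have trivial norm, because $\hh^w=0$. So $T^0_\infty=U^{-1}\exp(\Hb_{<0})\,U$. Put
\[
Y_\infty=T(K_\infty)/T^0_\infty,\qquad
Y_y=\{g\in G(K_y)/G(\mathcal O_y):\Ad g^{-1}(L)\in\g(\mathcal O_y)\}\quad(y\in\C).
\]
Every point of $\X_p$ has the form $(\Ad g^{-1}(L),U\tau^{-1}g)$ with $g\in G(K)$ and $\tau\in T(K_\infty)$. Since $G$-bundles on the affine line are trivial, $G(K)/G(\C[z])$ is the restricted product of the $G(K_y)/G(\mathcal O_y)$, $y\in\C$. Hence
\[
\X_p=T(K)\Big\backslash{\prod_{y\in\mathbb P^1}}'\,Y_y ,
\]
and $T(\mathbb A)$ acts on $\X_p$.

Let $\theta\in T(\mathbb A)$ have finitely many non trivial components, all at finite places. It takes $(L_1,U_1)$ to $(L_2,U_2)$ if and only if there are $g_1,g_2\in G(K)$ with
\[
L_k=\Ad g_k^{-1}(L),\qquad g_2^{-1}\theta_yg_1\in G(\mathcal O_y)\ \ (y\in\C),\qquad U_2g_2^{-1}g_1U_1^{-1}\in\exp\gb_{<0}.
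\]
For $g_1,g_2$ of bounded degree these conditions are constructible. So the graph of $\theta$ is as required in Lemma~\ref{lem:modl}.

\begin{proposition}\label{prop:fibres}
(i) If $\Sigma_p$ is not minimal, then $\chi(\X_p)=0$.

(ii) Let $\Sigma_p\in\Hur$ be as in Lemma~\ref{lem:generic}. Then $\chi(\X_p)$ and the number of stationary points in $\X_p$ are both equal to $[Q^\vee:\sum_j\Z\alpha_j^\vee]$.
\end{proposition}

\begin{proof}
(i) If $L(y)$ is regular semisimple, then $Y_y=T(K_y)/T_y^0$. For any other finite $y$, some congruence subgroup of $T(K_y)$ acts trivially on $Y_y$. Indeed, the gradients $\nabla I(L)$ of invariant polynomials span the Lie algebra of $T$ and lie in $\Ad g(\g(\mathcal O_y))$ for every $g\in Y_y$.

Thus, for a suitable modulus $\mathfrak m$, the generalized Jacobian $J=\Jac_{\mathfrak m}(\Sigma)\otimes Q^\vee$ acts on $\X_p$ through the norm. Its elements are represented by ideles with finitely many non trivial components, all over $\C$. Consider the homomorphism
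\[
J\to\Jac(\Sigma)\otimes Q^\vee,\qquad D\mapsto\sum_{\gamma\in W'}\gamma D .
\]
Stabilizers of points of $Y_y$ are bounded, so their elements have zero divisor. Therefore any $D$ with a fixed point in $\X_p$ lies in the kernel.

The image is an abelian variety of dimension $\kappa(\Sigma)>0$. For all large primes $\ell$ the kernel is $\ell$-divisible, so some $D$ of order $\ell$ has nonzero image. By Lemma~\ref{lem:modl}, all large primes divide $\chi(\X_p)$.

(ii) By Jordan decomposition \cite{KL}, $Y_y$ may be computed in the centralizer of $p(y)$. This is a torus or a Levi subgroup with one pair of roots $\pm\alpha$. In the second case the computation takes place on the tree of $PGL_2$, and there are two possibilities.

At $y=u_j$ the function $\alpha_j(p)$ vanishes to order $\frac12$. The admissible vertices are the two ends of an edge. So $Y_y$ has one point in each component of the affine Grassmannian of the Levi subgroup. That is, $Y_y\cong Q^\vee/\Z\alpha_j^\vee$, and $T(K_y)$ acts by translations through $T(K_y)/T^0_y=Q^\vee/(1-s_{\alpha_j})Q^\vee$. At each point of $Y_y$ the integral centralizer of $L$ is generated over $\mathcal O_y$ by the centre of the Levi subalgebra and by the $sl_2$-component of $L$. It therefore consists of all equivariant germs without a pole.

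At a point $y\ne u_j$ on a mirror, $T$ is split and $\alpha(p)$ has a simple zero. The admissible vertices are those within distance one of the apartment of $T$. So $Y_y$ consists of two orbits. The first is $T(K_y)/T(\mathcal O_y)$, and there the integral centralizer is $\hh\otimes\mathcal O_y$. The second is the orbit of $\exp(E_\alpha/(z-y))$. Its stabilizer is $\{\theta\in T(\mathcal O_y):\alpha(\theta(y))=1\}$, and its integral centralizer does not contain $\alpha^\vee$. Call such points $y$ nodes.

By \eqref{eq:stat}, a point of $\X_p$ is stationary exactly when it lies in the first orbit at every node. These points form one orbit of $T(\mathbb A)$. The coinvariants of $\Jac\Sigma\otimes Q^\vee$ form an abelian variety of dimension $\kappa=0$. So the degree identifies \eqref{eq:pic} with $(Q^\vee)_{W'}$. Dividing further by the stabilizers at the $u_j$, we find that the orbit is $Q^\vee/\sum_j\Z\alpha_j^\vee$.

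For a large prime $\ell$, choose at each node a constant $\theta_y\in T(\mathcal O_y)$ of order $\ell$ with $\alpha(\theta_y)\ne1$. Put $\theta_y=1$ elsewhere. Then $\theta$ fixes all stationary points. Conversely, if $\theta$ fixes a point, then $\theta=\theta^0s$, where $\theta^0\in T(K)$ and $s$ lies in the product of the local stabilizers. So $\theta^0$ is bounded everywhere, and hence constant on $\Sigma$. It lies in $T^0_\infty$, so $\theta^0=1$. Thus each $\theta_y$ lies in the local stabilizer, and the point is stationary. By Lemma~\ref{lem:modl}, $\chi(\X_p)$ is congruent to the number of stationary points modulo all large primes.
\end{proof}

\begin{theorem}\label{thm:count}
For almost all $c\in\C^r$, the stationary points of $\X(c)$ map onto the fibre of $\N\colon\Hur\to\C^r$ over $c$, and their number is
\begin{equation}\label{eq:chi}
\chi(\Gr_\Lambda)=\frac1{r!}\prod_{a=1}^r\frac{i+k_a}N\ \sum_{w=s_{\alpha_1}\cdots s_{\alpha_r}}\bigl[Q^\vee:\Z\alpha_1^\vee+\dots+\Z\alpha_r^\vee\bigr].
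\end{equation}
The sum runs over $\Red(w)$.
\end{theorem}

\begin{proof}
Minimal curves with fewer than $r$ finite branch points form finitely many manifolds of dimension less than $r$. Their image under $\N$ has measure zero, and so does the image of the exceptional set of Lemma~\ref{lem:generic}. Take $c$ outside both images. Apply the additivity of $\chi$ to the constructible map that sends a point of $\X(c)$ to the invariants of $L$. Its fibres are the sets $\X_p$. By \eqref{eq:stat} and Propositions~\ref{prop:cells} and \ref{prop:fibres}, both $\chi(\Gr_\Lambda)$ and the number of stationary points equal the sum of the indices over the points of $\Hur$ above $c$. The index is constant on each component of $\Hur$. Now Proposition~\ref{prop:degree} gives \eqref{eq:chi}.
\end{proof}

\section{Dispersionless limit}\label{sec:limit}

We return to the hierarchy and assume \eqref{eq:P}.

\begin{proposition}\label{prop:sheets}
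All stationary points of $\X$ lie in $\M$. Over a dense Zariski open subset of $\C^r$, the map $\N\colon\M_r\to\C^r$ is a covering with $\chi(\Gr_\Lambda)>0$ sheets.
\end{proposition}

\begin{proof}
At a stationary point the leading terms of $\Ad U(Z_L)$ span $\Hs_{>0}$. So the graded lattice of Proposition~\ref{prop:cells} contains $\Hs_{>0}$. By Lemma~\ref{lem:lattice} of the appendix, it is $\g[z]$. Theorem~\ref{thm:count} now gives the number of points in almost every fibre of the algebraic map $\N\colon\M_r\to\C^r$. A dominant map with finite generic fibres is a covering over a dense open set.
\end{proof}

Near a generic $c$, the series $p$ identifies each sheet of $\M_r$ with a sheet of $\Hur$. Following \cite{Pa}, the \emph{dispersionless limit} on a sheet is the limit as $\e\to0$ of the Dirac reduction of \eqref{eq:pencil} to its loop space.

\begin{proposition}\label{prop:limit}
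On each sheet and for generic $\lambda$ this limit exists. It depends linearly on $\lambda$, and it is the Poisson pencil of hydrodynamic type with metric \eqref{eq:metric}.
\end{proposition}

\begin{proof}
Choose local coordinates $(\N,y)$ on $\M$ in which the sheet is $y=0$. On the sheet the $\N$-rows of $A_\lambda$ vanish. By Lemma~\ref{lem:ultra}(i), the $yy$-block is then invertible for generic $\lambda$. So the brackets $\{\N,y\}_\lambda$ are $O(1)$, and the inverse of $\{y,y\}_\lambda$ is a formal series of order $\e$. Hence the Dirac bracket exists and differs by $O(\e)$ from the restriction of $\{\N_a,\N_b\}_\lambda$. Its limit is a Poisson bracket of hydrodynamic type, linear in $\lambda$. By \cite{DN} such a bracket is determined by its metric $\tilde g_\lambda$, if that is non degenerate.

Let $I$ and $J$ be invariant polynomials. At $\e=0$ the function $I(L(\lambda))$ is gauge invariant, with gradient $Y=\nabla I/(z-\lambda)$, where $\nabla I$ is evaluated at $L(\lambda)$. Still at $\e=0$,
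\[
P_\lambda Y=[\nabla I,L(z)]-[\nabla I,L(z)-L(\lambda)]=0 .
\]
By skew symmetry, corrections of order $\e$ to the densities $I(L(\lambda))$ and $J(L(\lambda))$ do not affect their bracket at order $\e^0$. Only the term $\e\partial_x$ of $\mathcal L$ contributes, and the coefficient of $\delta'$ is $-(\nabla I|\nabla J)$.

On the sheet the differentials of these two functions lie in $\ker A_\lambda$, which is spanned by the $d\N_a$. Therefore $\tilde g_\lambda(dI,dJ)=-(\nabla I|\nabla J)$. This says that $\tilde g_\lambda$ is induced from the form $-(\cdot|\cdot)$ on $\hh$ by the local isomorphism $u\mapsto p(\lambda)$. By \eqref{eq:rauch} and \eqref{eq:orth},
\[
-\bigl(dp(\lambda)\,\big|\,dp(\lambda)\bigr)=\sum_j\frac{\psi_j^2\,du_j^2}{u_j-\lambda},
\]
and this is the inverse of \eqref{eq:metric}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $[w]$ be a regular class with $\det(1-w)\neq0$, whose gradation satisfies \eqref{eq:P}. Let $\Lambda$ be a regular element of its Heisenberg subalgebra, of any grade $i\geqslant1$. Put
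\[
n=\frac{|\Red(w)|}{r!}\prod_{a=1}^r\frac{i+k_a}N .
\]
\begin{itemize}
\item[(i)] Over a generic point of $\C^r$ the variety $\M_r$ has exactly $\chi(\Gr_\Lambda)$ sheets. This number is given by \eqref{eq:chi}.
\item[(ii)] On every sheet the dispersionless limit exists. It is the pencil of the semisimple solution \eqref{eq:F} of \eqref{eq:WDVV}, which has charge $1-2i/N$ and degrees $(i+k_a)/N$. The unity is flat if and only if $i<N$.
\item[(iii)] The sheets give exactly $n$ different germs $F$. They are the roots of a monic polynomial of degree $n$ over $\C[t]$.
\item[(iv)] If $[w]$ is primitive, this polynomial is irreducible, $n=\chi(\Gr_\Lambda)$, and the monodromy group of the metric $g_0$ is $W$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is Proposition~\ref{prop:sheets}. Part (ii) follows from Propositions~\ref{prop:limit} and \ref{prop:wdvv}.

By Theorem~\ref{thm:count} every sheet of $\Hur$ occurs, and by Proposition~\ref{prop:degree} there are $n$ of them. They give different germs, because the Hessian separates points. The characteristic polynomial of $F$ has coefficients in $\C[t]$, because $F$ is integral. This proves (iii).

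Let $[w]$ be primitive. The reflections of any factorization in $\Red(w)$ generate $W$. Their coroots then span $Q^\vee$, so every index in \eqref{eq:chi} is $1$. The braid group acts transitively on the reduced factorizations of such an element \cite{BGRW}. Hence $\Hur$ is connected, and the polynomial is irreducible. The components of $p(0)$ are flat coordinates of $g_0$. Continuation along a loop can only replace $p(0)$ by another branch. All branches are reached by translating the whole configuration $\{u_j\}$ along loops. So the monodromy group is $W'=W$.
\end{proof}

\begin{remark}
As a function on $\Hur$, the Hessian $\Omega$ does not depend on $\Lambda\in\Hs$. The solutions for different $\Lambda$ are thus related by Legendre-type transformations, cf.\ \cite[App.~B]{Du}. Theorem~\ref{thm:main} shows how these transformations change the number of branches.
\end{remark}

\section{Examples}\label{sec:ex}

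\paragraph{Coxeter classes}
Here $N$ is the Coxeter number, the $k_a$ are the exponents, and $|\Red(w)|=r!\,N^r/|W|$. So the hierarchy of grade $i$ gives a solution with
\[
n=\frac1{|W|}\prod_{a=1}^r(i+k_a)
\]
branches, in agreement with the value of $\chi(\Gr_\Lambda)$ in \cite{So}. The solution is polynomial only for $i=1$.

For $sl_2$ and $i=2k+1$, the function $\N_1$ is proportional to $u^{k+1}$. Then $F$ is proportional to $t^{(2k+3)/(k+1)}$, which has $k+1$ branches. For $sl_3$ and $i=2$ the degrees are $1$ and $\frac43$. After rescaling, $F=\frac12(t^1)^2t^2+(t^2)^{5/2}$, and indeed $n=3\cdot4/6=2$.

\paragraph{The class $D_4(a_1)$}
Here $N=4$ and $(k_a)=(1,1,3,3)$. For $i=1$ the potential computed in \cite{Pa} contains a single square root, so $n=2$ and $|\Red(w)|=192$. Therefore, for every odd $i$ and every regular $\Lambda$ of grade $i$,
\[
n=\chi(\Gr_\Lambda)=\frac{(i+1)^2(i+3)^2}{32}.
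\]
For $i=3$ we obtain a Frobenius manifold of charge $-\frac12$ and degrees $1,1,\frac32,\frac32$, whose potential is algebraic of degree $18$.

\paragraph{The class $-1$ in type $C_r$}
Take $N=2$, and let $\rho$ have eigenvalues $\pm\frac12$ in the vector representation. Then \eqref{eq:P} holds. For $r\geqslant2$ the class is not primitive and the nilpotent element is not distinguished, so even the case $i=1$ lies outside \cite{Pa,Di}.

A factorization of $-1$ is an ordered orthogonal basis of roots, taken up to sign. It consists of $k$ pairs $\varepsilon_a\pm\varepsilon_b$ and $r-2k$ long roots, and it has index $2^k$. Hence
\[
n=\Bigl(\frac{i+1}2\Bigr)^r\sum_k\frac{r!}{2^k\,k!\,(r-2k)!},\qquad
\chi(\Gr_\Lambda)=\Bigl(\frac{i+1}2\Bigr)^r\sum_k\frac{r!}{k!\,(r-2k)!}.
\]
For $r=3$ and $i=1$ there are seven sheets, which carry four different solutions.

\appendix
\section{Graded lattices containing $\Hs_{>0}$}

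\begin{lemma}\label{lem:lattice}
Under \eqref{eq:P}, the only graded lattice containing $\Hs_{>0}$ is $\g[z]$.
\end{lemma}

\begin{proof}
A graded lattice has the form $\lat=\Ad(g_0z^\mu)\,\g[z]$. Here $g_0$ lies in the centralizer $G_0$ of $\rho$, and $\mu$ lies in the coroot lattice of a Cartan subalgebra containing $\rho$. Put $\xi=\Ad g_0(\rho/N+\mu)$, so that $\sigma=\exp(2\pi\sqrt{-1}\ad\xi)$. After conjugation by $z^{\rho/N}$, the lattice is spanned by the $Xz^m$ with $[\xi,X]=sX$ and $m-s\in\Z_{\geqslant0}$.

The Voronoi cell of the coroot lattice is the set where all roots are at most $1$. By \eqref{eq:P}, $\rho/N$ is an interior point of it. So if $\mu\ne0$, then $\ad\xi$ has an eigenvalue greater than $1$, and
\begin{equation}\label{eq:gap}
N^2(\xi|\xi)-(\rho|\rho)=N^2(\mu|\mu)+2N(\rho|\mu)\geqslant2N,
\end{equation}
since this number is a positive multiple of $2N$.

The automorphism $\sigma$ and the compact torus of $\hh$ generate a compact group. Hence there is a $\sigma$-stable compact form of $\g$ whose adjoint operation $X\mapsto X^*$ preserves $\hh$. The lattice is fixed by a parabolic subgroup of $G_0$. Conjugating by this subgroup, we may assume that $\xi^*=\xi$.

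Choose an orthonormal basis $X_a$ of $\hh$ with $X_az^{m_a}\in\Hs$. Both $X_az^{m_a}$ and $X_a^*z^{1-m_a}$ lie in $\lat$. Therefore $X_a=X_a^++X_a^-$, where $X_a^+$ and $X_a^-$ have $\ad\xi$-eigenvalues $m_a$ and $m_a-1$. Pairing $[X_a,X_a^*]=0$ with $\xi$ gives $|X_a^+|^2=1-m_a$ and $|X_a^-|^2=m_a$. Thus $|[\xi,X_a]|^2=m_a(1-m_a)$.

The operator $D=\sum_a\ad X_a^*\ad X_a$ acts on the root space of a root $\beta$ of $\hh$ as the scalar $(\beta|\beta)$. Also $\xi\perp\hh$, because $\xi$ is fixed by $\sigma$. We have shown that
\begin{equation}\label{eq:energy}
N^2(D\xi|\xi)=s,\qquad\text{where }s=\sum_ak_a(N-k_a).
\end{equation}
All of this applies to the lattice $\g[z]$ as well, for which $N^2(\xi|\xi)=(\rho|\rho)$.

\emph{Types $A$, $D$, $E$.} By \eqref{eq:energy}, $N^2(\xi|\xi)=s/2=(\rho|\rho)$. So $\mu=0$ by \eqref{eq:gap}.

\emph{Type $G_2$.} The $k_a$ are the exponents modulo $N$ \cite{Sp}. For $N=2,3,6$ we get $s=2,4,10$. Both $N^2(\xi|\xi)$ and $(\rho|\rho)$ lie in $[s/2,3s/2]$. They differ by at most $s<2N$, so $\mu=0$.

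\emph{Type $F_4$.} For $N=2,3,4,6,8,12$ we get $s=4,8,12,20,44,92$. Both numbers now lie in $[s/2,s]$, and $s/2<2N$ for $N\leqslant6$. All lifts of $w$ to $G$ are conjugate, so \eqref{eq:P} determines $\rho$ up to conjugacy. For $N=8$ and $N=12$ it comes from the subregular and the principal $sl_2$ respectively \cite{Di}, and $(\rho|\rho)$ equals $30$ and $78$. In both cases $s-(\rho|\rho)=14<2N$.

In the two remaining types, let $v$ be a unit eigenvector of $\xi$ in the vector representation, with the largest eigenvalue $\vartheta>0$. It suffices to prove $\vartheta\leqslant\frac12$, because then $\ad\xi$ has no eigenvalue greater than $1$.

\emph{Type $C$.} The operator $\exp(2\pi\sqrt{-1}\,\xi)$ permutes the weight lines of $\hh$ according to $w$. Opposite weights lie in the same cycle, since $\hh^w=0$. So $v$ has nonzero components along some pair of opposite weights. Then the symplectic product of $X_av$ and $v$ is nonzero for some $a$. This forces $m_a-1=-2\vartheta$, so $\vartheta<\frac12$.

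\emph{Type $B$.} Let $\Pi$ be the orthogonal projection to the zero weight line of $\hh$. In the vector representation $\sum_aX_aX_a^*=1-\Pi$ and $D\xi=2\xi-\Pi\xi-\xi\Pi$. From $[\xi,X_a]=X_a^++(m_a-1)X_a$ we also get $D\xi=\sum_a[X_a^+,X_a^*]$. The operators $X_a^+$ and $(X_a^-)^*$ raise the eigenvalue of $\xi$, so they kill $v$. Taking the Hermitian product of $(D\xi)v$ with $v$ in both ways gives
\[
2\vartheta\,(1-|\Pi v|^2)=\sum_a|X_a^*v|^2=1-|\Pi v|^2 .
\]
The vector $v$ is isotropic and the zero weight line is not. Hence $|\Pi v|<1$, and $\vartheta=\frac12$.
\end{proof}

\end{document}
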